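\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}[section]
\newtheorem{pro}{Proposition}[subsection]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\uu}{\mathfrak u}\newcommand{\ft}{\mathfrak t}
\newcommand{\s}{\mathfrak s}\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}\newcommand{\z}{\mathfrak z}
\newcommand{\n}{\mathfrak n}\newcommand{\fk}{\mathfrak k}
\newcommand{\fc}{\mathfrak c}\newcommand{\uh}{{}^u\mathfrak h}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Heis}{Heis}\DeclareMathOperator{\supp}{supp}

\title{The topology of the unitary dual of a solvable algebraic group over a local field}
\author{Claude}
\date{Autonomous unpublished manuscript}

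\begin{document}
\maketitle

\begin{abstract}
We determine the Fell topology of the unitary dual of a solvable algebraic group over a local field of characteristic zero, archimedean or not, in terms of the Kirillov--Duflo parameters. Convergence is governed by the limits of coadjoint orbits and by the spectrum of a Weil representation attached to the directions in which the orbits degenerate. The result is deduced from a description of the support of a family of monomial representations.

\medskip\noindent{\it Keywords:} orbit method, unitary dual, Fell topology, Weil representation, solvable group.
\end{abstract}

\section{Introduction.}

The orbit method describes the unitary dual of a solvable algebraic group as a set \cite{Du}, and over a $p$-adic field it also gives the characters and the Plancherel measure \cite{M1}. Our purpose is to describe the dual as a topological space.

For nilpotent Lie groups, Kirillov conjectured and Brown \cite{Br} proved that the dual is homeomorphic to the space of coadjoint orbits. Leptin and Ludwig \cite{LL} extended this to exponential Lie groups. The $p$-adic unipotent case is treated by Boyarchenko and Sabitova \cite{BoS}; see also \cite{M2}. Beyond these classes, the results we know of concern semidirect products with an abelian normal factor (Baggett \cite{Ba}, Williams \cite{Wi}) and particular families, such as the Heisenberg motion groups \cite{EGL}. We treat all connected solvable algebraic groups over $\mathbb R$, $\mathbb C$ and the $p$-adic fields, including $p=2$. The answer is not the naive one: as soon as a compact torus acts on a Heisenberg group, limits of orbits no longer determine limits of representations (Section \ref{ex}).

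Let $k$ be a local field of characteristic zero and $\psi$ a non-trivial unitary character of $k$. Let $G=T\ltimes U$ be the group of points of a linear algebraic $k$-group, where $U$ is unipotent and $T$ is diagonalizable, that is, of multiplicative type, not necessarily split or connected. If $H$ is an algebraic subgroup, $T_H$ denotes its image in $T$, and $\uh=\h\cap\uu$. For $X\in\ft_H$, we write $X^H$ for a semisimple element of $\h$ above $X$. For $l\in\uu^*$ with stabilizer $G(l)$, we abbreviate $T_l=T_{G(l)}$ and $X^l=X^{G(l)}$. The group $T_l$ acts on the symplectic space $V_l=\uu/\uu(l)$ through a reductive factor of $G(l)$.

If a diagonalizable group $S$ acts on a symplectic space $V$, let $\W(V)$ be the set of its Weil representations: the extensions to $S\ltimes\Heis(V)$ of the irreducible representation of $\Heis(V)$ with central character $\psi$, viewed as representations of $S$. It is a principal homogeneous space under $\widehat S$, and it is canonically $\widehat S$ when $V$ is of the form $T^*L=L\oplus L^*$. Duflo attaches to $u\in\uu^*$ and $\chi\in\W(V_u)$ an element $\pi(u,\chi)$ of $\widehat G$, and this identifies $\widehat G$ with the set of $G$-orbits of such parameters.

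A {\it pair} $y=(H,\eta)$ consists of a closed subgroup and a unitary character of it. We put $I(y)=\Ind_H^G\eta$ and write $\prec$ for weak containment. When $H$ is algebraic, we say that $y$ is {\it compatible} with $(u,\chi)$ if the following hold.
\begin{itemize}
\item[(a)] $\eta(\exp X)=\psi(u(X))$ for $X\in\uh$.
\item[(b)] $u(X^H-X^u)=0$ for $X\in\ft_H\cap\ft_u$.
\item[(c)] Let $S$ be a reductive factor of $H\cap G(u)$. Define the symplectic $S$-module $N_y$ and $\omega_y\in\W(N_y)$ by $V_u\oplus N_y\simeq T^*(\uu/\uh)$ and $\chi\otimes\omega_y=\eta$. Then $1\prec\omega_y$.
\end{itemize}
These conditions do not depend on the choices made (see \ref{flat}). The first part of the paper proves the following.

\begin{main}\label{A}
Let $Y$ be a closed, conjugation invariant set of pairs $(H,\eta)$, with $H$ algebraic and $T_H$ in a finite set. Then $\pi(u,\chi)\prec\bigoplus_{y\in Y}I(y)$ if and only if some $y\in Y$ is compatible with $(u,\chi)$. If $V_u$ has a $T_u$-stable Lagrangian, condition {\rm(b)} may be omitted.
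\end{main}

In the second part we describe the closure of an arbitrary subset of $\widehat G$. After conjugation we may assume that $T_u\subset T$ fixes $u$. Choose a $T_u$-stable complement $C$ of $\uu(u)$ in $\uu$, and let
$$\Sigma=\{l\in\uu^*,\ l_{|C}=u_{|C}\}$$
be the corresponding slice. For $l\in\uu^*$, define the {\it moment} $\mu(l)\in\ft_l^*$ by $\mu(l)(X)=l(X^l-X)$.

A sequence of parameters $(l_n,\chi_n)$ has {\it constant type} if $T_{l_n}=S_0$ and $V_{l_n}\simeq V$ for a fixed group $S_0$ and a fixed symplectic $S_0$-module $V$. There are finitely many types. Fix $\chi^0\in\W(V)$, write $\chi_n=\tau_n\chi^0$ with $\tau_n\in\widehat S_0$, and choose $\lambda_n\in\s_0^*$ with $\tau_n\circ\exp=\psi\circ\lambda_n$ on a fixed small neighbourhood of $0$. Other choices change $(\lambda_n)$ by a bounded sequence.

\begin{main}\label{B}
Let $\Omega\subset\widehat G$. Then $\pi(u,\chi)$ lies in the closure of $\Omega$ if and only if there is a sequence $(l_n,\chi_n)$ of constant type, with $\pi(l_n,\chi_n)\in\Omega$, such that:
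\begin{itemize}
\item[\rm(i)] $l_n\in\Sigma$, $l_n\to u$, and $\lambda_n-\mu(l_n)$ is bounded in $\s_0^*$;
\item[\rm(ii)] $\mu(l_n)(X)=0$ for all $n$, whenever $X\in\s_0\cap\ft_u$ and $\lambda_n(X)$ does not tend to infinity;
\item[\rm(iii)] the group $S=T_u\cap G(l_n)$ is independent of $n$, the restrictions $\chi_{n|S}$ converge to some $\chi_\infty$, and $1\prec\omega$, where the symplectic $S$-module $N$ and $\omega\in\W(N)$ are defined by $V\simeq V_u\oplus N$ and $\chi_\infty=\chi\otimes\omega$.
\end{itemize}
If the weights of $T$ in $\uu$ are defined over $k$, then {\rm(ii)} may be omitted, and $1\prec\omega$ means that $\chi_\infty=\chi$ on the kernel of the action of $S$ on $N$.
\end{main}

The coadjoint orbit attached to $(l_n,\chi_n)$ passes through the forms on $\g$ which extend $l_n$ and $\lambda_n-\mu(l_n)$. So (i) says that these orbits have a limit point above $u$. The module $N$ consists of the symplectic directions lost in the limit, and (iii) is the correction they produce.

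The proof of Theorem \ref{A} is an induction on abelian ideals, based on a converse to Fell's theorem on the continuity of induction (Section \ref{loc}). Limits of pairs were used for nilpotent groups by Joy \cite{Jo}. The use of amenability in Section \ref{loc} is in the spirit of Sauvageot \cite{Sa} and of operator norm localization \cite{CTWY}. Theorem \ref{B} follows because a representation of $G$, tensored with a representation of an auxiliary Jacobi group, becomes an isolated piece of a monomial one. We do not use \cite{Br}, \cite{LL} or \cite{BoS}. Non-algebraic solvable Lie groups are not considered.

\section{Notation and generalities.}

\subsection{}\label{gen}
We pass to subsequences without changing the notation. A module $M$ over a diagonalizable group $S$ is semisimple. We write $M=M^S\oplus M_S$, where $M_S$ is the sum of the non-trivial simple submodules.

The reductive factors of an algebraic subgroup $H\subset G$ map isomorphically onto $T_H$. They are conjugate under $H\cap U$, and every diagonalizable subgroup $S$ of $H$ lies in one of them \cite[5.1]{BS}. If $H^S$ is the centralizer of $S$, induction along the central series of $H\cap U$ shows that
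\begin{equation}\label{dec}
\h_S\times H^S\longrightarrow H,\qquad (X,c)\longmapsto e^Xc,
\end{equation}
is a homeomorphism. Note that $\h_S\subset\uu$.

A subgroup of $S_0\subset T$ is {\it special} if it is the intersection of $S_0$ with the kernels of some weights of $T$ in $\bar k\otimes\uu$. There are finitely many of these. Each $T_l$ is special in $T$. Also $H\cap T$ is special in $T_H$, because a reductive factor of $H$ containing it is $vT_Hv^{-1}$ with $v\in U$ centralizing $H\cap T$.

\subsection{}
In each argument the groups $T_H$ range over a finite set. We choose a small neighbourhood $\ft_0$ of $0$ in $\ft$, a lattice if $k$ is $p$-adic, and put $\n=\ft_0+\uu$. Then $\exp$ is a homeomorphism of $\n$ onto an open neighbourhood of $U$, and $\n\cap\exp^{-1}(H)=\h\cap\n$ for the groups $H$ considered.

A linear form $\lambda$ on $\h$, or on $\g$, {\it represents} the character $\eta$ of $H$ if $\eta\circ\exp=\psi\circ\lambda$ on $\h\cap\n$. Such forms exist. Their restriction to $\h$ is $H$-invariant, and their restriction to $\uh$ is unique. For $X\in\ft_H$ we put $\lambda^s(X)=\lambda(X^H)$, which does not depend on the lift $X^H$.

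\subsection{}\label{weak}
Closed subgroups carry the Chabauty topology. We write $(H_n,\eta_n)\to(H,\eta)$ if $H_n\to H$ and $\eta_n(h_n)\to\eta(h)$ whenever $h_n\in H_n$ tends to $h$. This topology on pairs is metrizable. We use three classical facts.
\begin{itemize}
\item[(W1)] If $L\subset H\subset G$ are closed and $\sigma$ is a representation of $H$, then $\sigma\prec\Ind_L^H(\sigma_{|L})$, since $H$ is amenable.
\item[(W2)] If $y_n\to y$, then $I(y)\prec\bigoplus I(y_n)$ \cite[Theorem 4.2]{Fe}.
\item[(W3)] Let $A$ be a closed abelian normal subgroup, and let $a\in\widehat A$ have a locally closed orbit. If $\sigma,\sigma'$ are representations of $G(a)$ in which $A$ acts by $a$, then $\Ind\sigma\prec\Ind\sigma'$ if and only if $\sigma\prec\sigma'$ \cite{Gr}.
\end{itemize}
For $A=\exp\fa\subset U$ we identify $\widehat A$ with $\fa^*$ by means of $\psi$. Orbits of algebraic actions are locally closed.

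\section{Limits of algebraic subgroups.}

\subsection{}
\begin{lem}\label{rig}
Let $H_n$ be algebraic subgroups with $T_{H_n}=S_0$. Suppose that $H_n\to H$, and that $\h_n\to\h$ in the Grassmannian. Then $H$ is algebraic with Lie algebra $\h$, and $T_H$ is special in $S_0$. After extraction, for every diagonalizable $S\subset H$ there are $g_n\to1$ with $g_nSg_n^{-1}\subset H_n$.
\end{lem}

\begin{proof}
Consider the special subgroups $S_1\subset S_0$ such that, along a subsequence, $x_nS_1x_n^{-1}\subset H_n$ for a convergent sequence $x_n\in U$. The kernel of the action of $S_0$ on $\uu$ is one of them. Take $S_1$ maximal, and conjugate so that $x_n=1$.

Let $h_n\in H_n$ tend to an element $h$ with image $t\in S_0$. We show that $t\in S_1$. By (\ref{dec}), applied to $G$ and to $H_n$, we may assume that $h_n\in G^{S_1}$. Conjugating by an element of $U^{S_1}$, we may assume that $t$ is the semisimple part of $h$. Let $U'$ be the centralizer of $S_1$ and $t$ in $U$. The conjugation map $U^{S_1}\times TU'\to G^{S_1}$ is a submersion at $(1,h)$. So after conjugating by elements of $U^{S_1}$ tending to $1$, we have $h_n\in TU'$.

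The semisimple part of $h_n$ is then $v_nt_nv_n^{-1}$, with $v_n\in U'$ and $t_n\to t$. It lies, together with $S_1$, in a reductive factor $v_n'S_0v_n'^{-1}$ of $H_n$, where $v'_n\in U$. Then $v'_n$ commutes with $S_1$, and $v_n^{-1}v'_n$ commutes with $t_n$, hence with $t$ for large $n$. Thus $v'_n\in U'$. It follows that $H_n$ contains the smallest special subgroup containing $S_1$ and $t$. By maximality, $t\in S_1$.

Hence $H=S_1\ltimes(H\cap U)$. Since $H_n\cap\exp\n=\exp(\h_n\cap\n)$, we get $H\cap U=\exp(\h\cap\uu)$ and $\h=\s_1\oplus(\h\cap\uu)$. Finally, any $S$ is conjugate into $S_1$ by an element of $H$, which is a limit of elements of $H_n$.
\end{proof}

In particular, for $X\in\ft_H$ the lifts can be chosen so that $X^{H_n}\to X^H$. If $S\subset H_n$ for all $n$, then $(\h_n)_S\to\h_S$, and these modules are isomorphic for large $n$.

\subsection{}
Keep these notations, and let $\lambda_n\in\h_n^*$ represent a character $\eta_n$ of $H_n$.

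\begin{lem}\label{forms}
If $(H_n,\eta_n)$ converges, then $\lambda_n$ is bounded. If $\lambda_n\to\lambda\in\h^*$, a subsequence of $(H_n,\eta_n)$ converges to a pair $(H,\eta)$ with $\eta$ represented by $\lambda$.
\end{lem}

\begin{proof}
If $\lambda_n$ is unbounded, there are $X_n\in\h_n$ tending to $0$ such that $\eta_n(\exp X_n)$ does not tend to $1$. For the second assertion, we may assume that a reductive factor $S_1$ of $H$ lies in all $H_n$. The characters $\eta_{n|S_1}$ are equicontinuous, so a subsequence converges. A convergent sequence $h_n\in H_n$ has the form $t\exp X_n$, with $t\in S_1$ fixed and $X_n\in\h_n\cap\n$ convergent. The assertion follows.
\end{proof}

\section{Method of localization.}\label{loc}

\subsection{}
The following converse to (W2) uses only the amenability of $G$.

\begin{pro}\label{ONL}
Let $b\in C^*(G)$ and $\delta>0$. Let $y_n=(H_n,\eta_n)$ be pairs and $F_n\subset G/H_n$ closed sets such that $\|I(y_n)(b)1_{F_n}\|>\delta$. Then there are $g_n$ with $g_nH_n\in F_n$ such that a subsequence of the conjugates $g_n\cdot y_n$ converges to a pair $y$ with $I(y)(b)\ne0$.
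\end{pro}

\begin{proof}
Choose $\varphi\in C_c(G)$ with $\|b-\varphi\|<\delta/4$. Write $I_n=I(y_n)$, and take a unit vector $\xi$ supported in $F_n$ with $\|I_n(\varphi)\xi\|>3\delta/4$.

By amenability there is a probability measure $m$ on $G$, with continuous density and compact support $D_0$, such that $\|m*\delta_g-m\|\le\varepsilon^2$ for $g^{\pm1}\in\supp\varphi$. Here $\varepsilon\|\varphi\|_1<\delta/4$. For $x\in G/H_n$, let $m_x$ be the image of $m$ under $g\mapsto gx$. Its square root is a unit half-density on $G/H_n$, and $\|\sqrt{m_{gx}}-\sqrt{m_x}\|\le\varepsilon$ for these $g$.

The isometry $\xi\mapsto(x\mapsto\xi(x)\otimes\sqrt{m_x})$ therefore intertwines $I_n(\varphi)$ and $I_n(\varphi)\otimes1$ up to an error less than $\delta/4$. Hence, for some $z\in G/H_n$, the function $\xi_n(x)=\xi(x)\sqrt{m_x}(z)$ satisfies $\|I_n(\varphi)\xi_n\|>\frac\delta2\|\xi_n\|$. Choose $g_nH_n$ in its support, which lies in $F_n\cap D_0^{-1}z$. Replace $y_n$ by $g_n\cdot y_n$ and normalize $\xi_n$. Then $\xi_n$ and $\zeta_n=I_n(\varphi)\xi_n$ are supported in $DH_n$, for a compact set $D$ independent of $n$.

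We may assume that $H_n\to H$. Fix $\kappa_0\in C_c(G)$ with $0\le\kappa_0\le1=\kappa_0(1)$, and normalize the Haar measure of $H_n$ by $\int_{H_n}\kappa_0=1$. These measures converge to a Haar measure of $H$, and the modular functions converge too \cite[VIII, \S5]{Bou}. Take $\kappa\ge0$ in $C_c(G)$ equal to $1$ on $D\supp\kappa_0$, and put
$$\kappa_n(g)=\kappa(g)\big/\max\Big(1,\int_{H_n}\kappa(gh)\,dh\Big).$$
The $\kappa_n$ converge uniformly to the analogous function $\kappa_\infty$ for $H$. View the vectors of $I_n$ as functions on $G$. For those supported in $DH_n$ we have $\|\xi\|^2=\int_G|\xi|^2\kappa_n$.

The $\xi_n$ are bounded in $L^2_{\rm loc}(G)$; let $\xi_\infty$ be a weak limit. Then $\zeta_n=\varphi*\xi_n$ converges locally uniformly to $\zeta=\varphi*\xi_\infty$, and
$$\int|\xi_\infty|^2\kappa_\infty\le1,\qquad\int|\zeta|^2\kappa_\infty\ge\delta^2/4.$$
Since $\zeta\ne0$, the transformation law of $\zeta_n$ under $H_n$ shows that $y_n$ converges to a pair $y=(H,\eta)$. Both $\xi_\infty$ and $\zeta$ are vectors of $I(y)$ supported in $DH$. So $\|I(y)(\varphi)\|\ge\delta/2$, and $I(y)(b)\neq0$.
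\end{proof}

\subsection{}
\begin{cor}\label{local}
Let $A$ and $a$ be as in {\rm(W3)}, and let $\sigma$ be a representation of $G(a)$ in which $A$ acts by $a$. Let $Y$ be a closed invariant set of pairs $(H,\eta)$ with $H\supset A$, and let $Y_a$ be the subset where $\eta_{|A}=a$. If $\pi=\Ind_{G(a)}^G\sigma\prec\bigoplus_YI(y)$, then $\sigma\prec\bigoplus_{Y_a}\Ind_H^{G(a)}\eta$.
\end{cor}

\begin{proof}
By (W3), it suffices to show that $\pi(b)=0$ for every $b\in C^*(G)$ annihilated by all $I(y)$, $y\in Y_a$. The spectral measure $E$ of $\pi_{|A}$ is carried by $G.a$. So if $\pi(b)\ne0$, then $\|\pi(b)E(Q)\|>\delta>0$ for some compact $Q\subset G.a$.

Choose $c_n\in C_c(\widehat A)$ with values in $[0,1]$, equal to $1$ on $Q$, with supports shrinking to $Q$. They are multipliers of $C^*(G)$, and $\|\pi(bc_n)\|>\delta$. Hence $\|I(y_n)(bc_n)\|>\delta$ for some $y_n\in Y$. In $I(y_n)$, the multiplier $c_n$ is multiplication by $gH_n\mapsto c_n(g.\eta_{n|A})$. Apply Proposition \ref{ONL}, with $F_n$ the set where $g.\eta_{n|A}\in\supp c_n$. We get $y\in Y$ with $\eta_{|A}\in Q$ and $I(y)(b)\ne0$. This $y$ is conjugate to an element of $Y_a$, a contradiction.
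\end{proof}

\begin{center}{\bf Weil representations of diagonalizable groups.}\end{center}

\section{The Heisenberg group.}

\subsection{}\label{witt}
Let $S$ be diagonalizable. A symplectic $S$-module $V$ is {\it hyperbolic} if it has a stable Lagrangian, and {\it anisotropic} if it has no non-zero stable isotropic subspace. In the latter case $S$ acts through a compact quotient. We write $\overline V$ for $V$ with the opposite form.

Witt's theorem holds for these modules. Thus cancellation is allowed, and for $L$ a maximal stable isotropic subspace, the class of the anisotropic module $L^\perp/L$ does not depend on $L$. A given module carries finitely many classes of invariant symplectic forms.

Commuting elements of $Sp(V)$ have commuting lifts in the metaplectic group (\cite[Chap.~2, II.5]{MVW}; the archimedean case is classical). Hence $\W(V)$ is non-empty and depends only on the class of $V$. The tensor product maps $\W(V)\times\W(V')$ to $\W(V\oplus V')$. The natural representation in $L^2(L)$ is a base point of $\W(T^*L)$, and it does not depend on the stable Lagrangian. This gives $\W(T^*L)=\widehat S$, and $\W(V)=\W(L^\perp/L)$ for any stable isotropic $L$; compare \cite[\S7.2]{M1}. Adding a trivial module to $V$ only multiplies the elements of $\W(V)$ by a multiplicity.

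\subsection{}\label{heis}
Let $G=T\ltimes\Heis(W)$, where $T$ acts symplectically on $W$. Let $Z=\exp\z$ be the centre of $\Heis(W)$, and let $u$ be the form which vanishes on $W$ and is the identity on $\z=k$. Each $\chi\in\W(W)$ defines a representation $\pi$ of $G$. By the Stone--von Neumann theorem, $\sigma\mapsto\pi\otimes\sigma$ identifies the representations of $T$ with those of $G$ in which $Z$ acts by $\psi$, and it respects weak containment in both directions.

Call a pair $y=(H,\eta)$ {\it standard} if $H=S_0\ltimes\exp(L+\z)$, with $S_0\subset T$ and $L$ a stable isotropic subspace of $W$, and $\eta=\psi\circ u$ on $\exp(L+\z)$. Every algebraic pair with $Z\subset H$ and $\eta_{|Z}=\psi$ is conjugate to a standard one. Indeed, first put a reductive factor in $T$; then conjugate by an $S_0$-fixed vector of $W$ to make $\eta$ trivial on $L$.

For standard $y$ we have $N_y=\overline{L^\perp/L}$. Decomposing $W=T^*L\oplus L^\perp/L$ gives
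\begin{equation}\label{star}
I(y)\simeq\pi\otimes\Ind_{S_0}^T\omega_y .
\end{equation}

\begin{lem}\label{twist}
Let $(N,B)$ be a symplectic $S$-module and $\omega\in\W(N)$. Let $w\in N$ satisfy $B(w,Xw)=0$ for all $X\in\s$, and let $S_w$ be its stabilizer. If $1\prec\omega_{|S_w}$, then $1\prec\omega$.
\end{lem}

\begin{proof}
Take $T=S$, $W=N$ and $\chi=\omega$. The standard pair $y=(S\times Z,1\times\psi)$ has $\omega_y=\bar\omega$. By the hypothesis on $w$, the extension of $u$ by zero on $\s$ represents all the conjugates $e^{cw}\cdot y$, $c\in k$. As $c\to\infty$, they converge to the standard pair $y'$ with group $S_w\ltimes\exp(\s w+\z)$ and character trivial on $S_w$. Since $S_w$ acts trivially on $\s w$, the representation $\bar\omega_{|S_w}$ is a multiple of $\omega_{y'}$. By (W1), (W2) and (\ref{star}), $1\prec\Ind_{S_w}^S\omega_{y'}\prec\bar\omega$.
\end{proof}

\subsection{}\label{flat}
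We return to a general $G$, and let $y=(H,\eta)$ satisfy (a). Then $\uh$ is isotropic for $u([\cdot,\cdot])$, and (b) does not depend on the lifts. Let $\Lambda$ be the image of $\uh$ in $V_u$. The module in (c) exists, namely
$$N_y=\overline{\Lambda^\perp/\Lambda}\oplus T^*\big(\uu(u)/(\uu(u)\cap\h)\big),$$
and it is unique by cancellation. Condition (c) implies the same condition on every diagonalizable subgroup of $H\cap G(u)$.

\begin{lem}\label{lflat}
There is a diagonalizable subgroup $R\subset H\cap G(u)$ with the following properties.
\begin{itemize}
\item[\rm(1)] Condition {\rm(c)} is equivalent to $1\prec\omega_{y|R}$.
\item[\rm(2)] If $z\in\uu_R$ satisfies $u([z,\uh])=0$ and $u([z,[z,X]])=0$ for all $X\in{\rm Lie}\,R$, then $z\in\h$.
\end{itemize}
In particular $\uu(u)_R\subset\h$, and $\h_R$ is a maximal $R$-stable isotropic subspace of $\uu_R$. If $V_u$ is hyperbolic, the second hypothesis on $z$ is superfluous.
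\end{lem}

\begin{proof}
Start with $R=S$. As long as $(N_y)_R$ contains a vector $w\ne0$ with $B(w,Xw)=0$ for all $X\in{\rm Lie}\,R$, replace $R$ by $R_w$. This stops after finitely many steps, and Lemma \ref{twist} gives (1). At the end $(N_y)_R$ is anisotropic, so $\uu(u)_R\subset\h$. If $z$ is as in (2), its class in $\Lambda^\perp/\Lambda$ is zero, so $z\in\h_R+\uu(u)_R\subset\h$. If $V_u$ is hyperbolic, then so is $(N_y)_R$, which is therefore zero.
\end{proof}

\section{Induction steps in the construction of $\widehat G$.}

\subsection{}\label{duflo}
The representation $\pi(u,\chi)$ is the representation $\pi_{g,\tau}$ of \cite{Du}, where $g$ is the form of unipotent type extending $u$ and $\chi$ is the tensor product of $\tau$ with the metaplectic representation. The construction is recalled in \cite[\S\S6--7]{M1}. It is compatible with products and with inflation from quotients by normal unipotent subgroups. It gives $\chi$ when $U=1$, and the representation $\pi$ of \ref{heis} in the Heisenberg case.

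We also need its behaviour under induction. Let $\fa\subset\uu$ be a $G$-stable abelian ideal, $A=\exp\fa$ and $a=u_{|\fa}$. Let $G_1=G(a)/\exp(\ker a)$, and let $u_1$ be the form on $\uu_1=\uu(a)/\ker a$ induced by $u$. We have $A.u=u+\uu(a)^\perp$. The stabilizer of $u_1$ in $G(a)$ is $G(u)A$, and $V_{u_1}=L^\perp/L$, where $L$ is the image of $\fa$ in $V_u$. Thus $\W(V_{u_1})=\W(V_u)$, and
\begin{equation}\label{ind}
\pi(u,\chi)=\Ind_{G(a)}^G\pi(u_1,\chi).
\end{equation}
As an $S$-module, for $S\subset G(u)$ diagonalizable, $\uu/\uu(a)$ is dual to $L$. So a pair with $H\supset A$ and $\eta_{|A}=a$ satisfies (a), (b), (c) for $(u,\chi)$ if and only if its image in $G_1$ does so for $(u_1,\chi)$.

\subsection{}\label{alt}
Let $\z\subset\uu$ be a subspace fixed pointwise by $G$, on which $u$ is injective; thus $\dim\z\le1$. One of the following holds.
\begin{itemize}
\item[(I)] There is a $G$-stable abelian ideal $\fa$ with $\z\subsetneq\fa\subset\uu$ and $[\uu,\fa]\subset\z$.
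\item[(II)] $U=1$, or $U=\Heis(W)$ with centre $\exp\z$ and $W$ an anisotropic $T$-module.
\end{itemize}
Indeed, let $\fc/\z$ be the centre of $\uu/\z$. If (I) fails and $U\ne1$, then $\z\ne0$ and the form $u([\cdot,\cdot])$ on $\fc/\z$ is non-degenerate and anisotropic. So $\uu$ is the sum of $\fc$ and its centralizer. This centralizer is an ideal which meets $\fc$ in $\z$, so it equals $\z$.

In case (I), we pass to $G_1$ and $\z_1=\fa/\ker a$, and $\dim\uu/\z$ decreases. In case (II), we may conjugate $u$ so that it vanishes on $W$.

\subsection{}\label{pres}
Starting from $\z=0$ and iterating, we reach case (II). The module $W$ obtained is the anisotropic part of $V_u$. We get an algebraic subgroup $P\supset G(u)$ with $T_P=T_u$, and a homomorphism
$$\phi:P\longrightarrow T_u\ltimes\Heis(W)$$
whose image contains $W$. It maps a reductive factor of $G(u)$ onto $T_u$, the form $u$ on $\fb={}^u\mathfrak p$ is the central coordinate of $d\phi$, and
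$$\pi(u,\chi)=\Ind_P^G(\pi\circ\phi),$$
with $\pi$ as in \ref{heis}.

Let $\fb_0\subset\fb$ be the inverse image of the centre of $\Heis(W)$. Its image $L$ in $V_u$ is isotropic, and $L^\perp/L=W$. Applying the equality $A.u=u+\uu(a)^\perp$ at each step gives
\begin{equation}\label{puk}
u+\fb^\perp\subset\exp(\fb_0).u .
\end{equation}

\begin{center}{\bf Monomial representations.}\end{center}

\section{Proof of Theorem \ref{A}.}

We choose $T$ so that $T_u$ fixes $u$, and take $X^u=X$. Let $\z$ be as in \ref{alt}, and suppose that every pair of $Y$ contains $Z=\exp\z$ and equals $\psi\circ u$ on it. The theorem is the case $\z=0$. We argue by induction on $\dim\uu/\z$, and write $\pi=\pi(u,\chi)$.

\subsection{Case (II).}
If $U=1$, read the following with $W=0$ and $Z=1$.

Let $y$ be compatible with $(u,\chi)$. Write $y=e^w\cdot y^0$, with $y^0$ standard and attached to $S_0$ and $L$. By (a), $w\in L^\perp$. Since $\exp L$ preserves $y^0$, we may take $w$ in a stable complement of $L$ in $L^\perp$, which we identify with $N_{y^0}$ up to sign. Condition (b) is the hypothesis on $w$ in Lemma \ref{twist}. Condition (c) says that $1\prec\omega_{y^0}$ on the stabilizer of $w$. So $1\prec\omega_{y^0}$, and $\pi\prec I(y)$ by (\ref{star}). If $W=0$, condition (b) is not used.

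Conversely, suppose that $\pi\prec\bigoplus I(y)$. By (\ref{star}) there are $y_n\in Y$ and $\nu_n\to1$ in $\widehat T$ with $\pi\otimes\nu_n\prec I(y_n)$. Let $T_0$ be the kernel of the action of $T$ on $W$. It is central in $G$, and acts in $\pi$ by a character $\chi_0$.

Each of the finitely many groups $T_H$ is compact modulo $T_H\cap T_0$. So there is a neighbourhood $O$ of $1$ in $\widehat T$ such that any $\nu\in O$ which is trivial on $T_H\cap T_0$ is trivial on $T_H$. By \ref{heis} there is $b\in C^*(G)$ such that $(\pi\otimes\nu)(b)=\theta(\nu)e$, where $e$ is a projection of rank one, $\theta\in C_c(O)$ and $\theta(1)=1$.

Proposition \ref{ONL} gives a limit $y=(H,\eta)$ of conjugates of the $y_n$ with $I(y)(b)\ne0$. We may take $y$ standard. Then $\nu_{|T_H}\prec\omega_y$ for some $\nu\in O$. On the central subgroup $T_H\cap T_0$ we have $\eta=\lim\eta_n=\lim\chi_0\nu_n=\chi_0$, so this subgroup acts trivially in $\omega_y$. Hence $\nu_{|T_H}=1$, and $y$ is compatible with $(u,\chi)$.

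\subsection{Case (I): decomposition along $A$.}
Define $\gamma:\uu\to(\fa/\z)^*$ by $\gamma(X)(\alpha)=u([X,\alpha])$. This map is $G$-equivariant. For $y=(H,\eta)\in Y$, let $\mathcal A_y$ be the affine space of those $a'\in\fa^*$ which agree with $\eta$ on $A\cap H$. The element $e^X$, for $X\in\uh$, acts on it by the translation $-\gamma(X)$. For $a'\in\mathcal A_y$ put
$$y[a']=(H(a')A,\ \eta\,a').$$
Partial Fourier transform realizes $\Ind_H^{HA}\eta$ in $L^2(\mathcal A_y)$. Disintegrating over the $H$-orbits, we see that $I(y)$ is a direct integral of the $I(y[a'])$. Hence
\begin{equation}\label{disint}
I(y)\prec\bigoplus_{a'\in\mathcal A_y}I(y[a']),\qquad I(y[a'])\prec I(y)\ \text{ for almost all }a'.
\end{equation}

The group $T_H$ acts on the affine space $\mathcal A_y/\gamma(\uh)$ with a fixed point. The direction of this space is the dual of
$$M_y=\{\alpha\in\fa,\ \gamma(\uh)(\alpha)=0\}/(\fa\cap\h).$$
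It follows that $T_{H(a')}$ is special in $T_H$.

\subsection{Case (I): the condition is sufficient.}
Let $y$ be compatible with $(u,\chi)$, so that $a\in\mathcal A_y$. Let $H_1$ be the kernel of the action of $H$ on $M_y$. Put $y'=(H',\eta')=(H_1(a)A,\eta a)$. Then $T_{H'}=T_{H_1}$.

For almost all $a'$ we have $H(a')\subset H_1$. Choose $a_n\to a$ with this property and with $I(y[a_n])\prec I(y)$. A subsequence of $y[a_n]$ converges to the restriction of $y'$ to a subgroup of $H'$. By (W1) and (W2), $I(y')\prec I(y)$. In view of (\ref{ind}) and the induction hypothesis, it suffices to prove that $y'$ is compatible with $(u,\chi)$.

Condition (a) is clear. Condition (b) is inherited from $y$, since lifts to $\h'$ may be taken in $\h$.

For (c), we claim that $S_1=S\cap H_1$ is a reductive factor of $H'\cap G(u)$. Let $S'\supset S_1$ be one. There is $\alpha\in\fa$ with $e^\alpha S'e^{-\alpha}\subset H_1$. This group fixes the restrictions to $\uh$ of both $u$ and $e^\alpha.u$, hence their difference $X\mapsto\gamma(X)(\alpha)$. As $S'$ acts trivially on $M_y$, the class of $\alpha$ in $\fa/(\fa\cap\h)$ is fixed by $S'$. So $\alpha\in\fa^{S'}+\fa\cap\h$, whence $S'\subset H_1$ and $S'=S_1$.

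Finally, $\uh'=(\uh\cap\ker\gamma)+\fa$ gives $T^*(\uu/\uh)\simeq T^*(\uu/\uh')\oplus T^*M_y$ as $S_1$-modules. Since $S_1$ acts trivially on $M_y$, the representation $\omega_{y|S_1}$ is a multiple of $\omega_{y'}$. This proves (c).

If $V_u$ is hyperbolic, so is $V_{u_1}$, and the induction ends with $W=0$. So (b) is then never needed.

\subsection{Case (I): the condition is necessary.}
Suppose that $\pi\prec\bigoplus I(y)$. Let $Y'$ be the closure of the set of all $y[a']$. By Lemma \ref{rig}, it satisfies the hypotheses of the theorem. Apply (\ref{disint}), (\ref{ind}), Corollary \ref{local} and the induction hypothesis. We get $y_n=(H_n,\eta_n)\in Y$ and $a_n\in\mathcal A_{y_n}$ such that $a_n\to a$ and
$$y_n'=y_n[a_n]\longrightarrow y'=(H',\eta'),$$
where $y'$ is compatible with $(u,\chi)$. We may assume that $T_{H_n}=S_0$ and $T_{H'_n}$ are constant. We shall show that suitable $A$-conjugates of the $y_n$ converge to a compatible pair.

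\subsubsection{}\label{choicef}
Let $\lambda_n\in\h_n^*$ represent $\eta_n$. Let $\lambda'_n$ be the form on $\h'_n$ equal to $\lambda_n$ on $\h_n(a_n)$ and to $a_n$ on $\fa$. By Lemma \ref{forms}, we may assume that it converges to a form $\lambda'$ representing $\eta'$.

Let $\s_b$ be the space of $X\in\s_0\cap\ft_u$ for which $\lambda_n^s(X)$ is bounded. Extract a subsequence for which $\s_b$ is maximal and $\lambda_n^s$ converges on $\s_b$. Then $\lambda^s_n(X)\to\infty$ for all other $X\in\s_0\cap\ft_u$.

There is $f\in\g^*$ such that
\begin{equation}\label{f}
f_{|\uu}=u,\qquad f_{|\h'}=\lambda',\qquad f_{|\s_b}=\lim\lambda_n^s .
\end{equation}
Indeed, by (a) the first two conditions define $f$ on $\h'+\uu=\ft_{H'}\oplus\uu$. For $X\in\ft_{H'}\cap\ft_u$, condition (b) then gives $f(X)=\lambda'(X^{H'})=\lim\lambda_n^s(X)$. So the third condition is consistent with them.

\subsubsection{}
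Choose $f_n\to f$ in $\g^*$ extending $\lambda'_n$. The form $f_n-\lambda_n$ on $\h_n$ vanishes on $\h_n(a_n)$, so it equals $X\mapsto a_n([\alpha_n,X])$ for some $\alpha_n\in\fa$. Conjugation of $y_n$ by an element of $A$ changes neither $y'_n$ nor $\lambda_n^s$. After such a conjugation we thus have $f_{n|\h_n}=\lambda_n$.

By Lemma \ref{forms}, we may assume that $y_n\to y=(H,\eta)\in Y$, with $\eta$ represented by $f$. So $y$ satisfies (a). If $X\in\ft_H\cap\ft_u$, then $\lambda_n^s(X)\to f(X^H)$. Hence $X\in\s_b$ and $f(X^H)=f(X)$, which is (b).

\subsubsection{}
It remains to prove (c). Let $R$ be given by Lemma \ref{lflat} for $y$. Conjugating all the data by elements tending to $1$, we may assume that $R\subset H_n$.

Write $f_n=f_n^0+\varepsilon_n$ according to $\g^*=(\g^*)^R\oplus(\g^*)_R$. Then $\varepsilon_n$ vanishes on $\h_n$. Also $\varepsilon_n\to0$, since $\g_R\subset\uu$ and $R$ fixes $u$. Put $B_n=f_n^0([\cdot,\cdot])$. For $X,X'\in\uh_n$ and $\alpha,\alpha'\in\fa$,
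\begin{equation}\label{Bn}
B_n(X+\alpha,X'+\alpha')=\gamma(X)(\alpha')-\gamma(X')(\alpha).
\end{equation}

Put $\fk_n=((\h_n)_R\cap\ker\gamma)+\fa_R\subset\h'_n$, and assume that $\fk_n\to\fk$. By (\ref{Bn}), $\fk$ is a stable isotropic subspace of $\uu_R$ for $u([\cdot,\cdot])$. Its dimension is $\dim\h_R+\dim(M_{y_n})_R$. Since $\h_R$ is maximal, $\fk$ is maximal too, and $(M_{y_n})_R=0$.

Therefore there is $X_n\in(\h_n)_R$ with $\gamma(X_n)=-\varepsilon_{n|\fa}$. This means that $e^{X_n}$ carries the $R$-fixed form $f^0_{n|\fa}$ to $a_n$, so that
\begin{equation}\label{inside}
e^{X_n}Re^{-X_n}\subset H_n(a_n).
\end{equation}
Let $D$ be a stable complement of $\fk$ in $\uu_R$. Changing $X_n$ by an element of $(\h_n)_R\cap\ker\gamma$, we find $p_n\in D\cap(X_n+\fa)$.

We claim that $p_n\to0$. For $q\in\fk_n$ and $t\in R$, formula (\ref{Bn}) and the vanishing of $\varepsilon_n$ on $\h_n$ give
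$$B_n(p_n,q)=-\varepsilon_n(q),\qquad B_n(p_n,tp_n)=-\varepsilon_n(tp_n)+\varepsilon_n(t^{-1}p_n).$$
Suppose that $p_n$ stays away from $0$ along a subsequence. Divide $p_n$ by a scalar of comparable size and pass to the limit. We obtain $p\in D$, $p\neq0$, such that $\fk$ and the translates $tp$ span an isotropic subspace. This contradicts the maximality of $\fk$, and proves the claim.

Since $e^{p_n}\in Ae^{X_n}$, it follows from (\ref{inside}) that $e^{p_n}Re^{-p_n}\subset H'_n$, and that $\eta'_n(e^{p_n}te^{-p_n})=\eta_n(t)$ for $t\in R$. In the limit, $R\subset H'$ and $\eta'=\eta$ on $R$.

The isotropic subspace $\h'_R$ contains $\fk$, so it equals $\fk$. Thus $(N_y)_R$ and $(N_{y'})_R$ are both the anisotropic part of $(\overline{V_u})_R$. Hence $\omega_y$ and $\omega_{y'}$ agree on $R$ up to multiplicity. Condition (c) for $y'$ gives $1\prec\omega_{y|R}$, and Lemma \ref{lflat} gives (c) for $y$. Theorem \ref{A} is proved. \qed

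\begin{center}{\bf Topology of the unitary dual.}\end{center}

\section{Restriction to a slice.}

\subsection{}
We restate Theorem \ref{A} without taking limits of subgroups. Let $u$, $C$ and $\Sigma$ be as in the introduction. Let $Y_0$ be an invariant set of algebraic pairs, with $T_H=S_0$ for all of them.

\begin{pro}\label{slice}
We have $\pi(u,\chi)\prec\bigoplus_{Y_0}I(y)$ if and only if there are $y_n=(H_n,\eta_n)\in Y_0$ and forms $f_n\in\g^*$ representing $\eta_n$ such that:
\begin{itemize}
\item[\rm(1)] $f_n$ is bounded, $f_{n|\uu}\in\Sigma$ and $f_{n|\uu}\to u$;
\item[\rm(2)] $f_n(X)=f_n(X^{H_n})$ for all $n$, whenever $X\in\s_0\cap\ft_u$ and $f_n(X^{H_n})$ does not tend to infinity;
\item[\rm(3)] the group $S=T_u\cap H_n\cap G(f_n)$ and the class of the $S$-module $\uu/\uh_n$ are constant, $\eta_{n|S}$ converges to some $\eta_\infty$, and $1\prec\omega$, where $V_u\oplus N\simeq T^*(\uu/\uh_n)$, $\omega\in\W(N)$ and $\chi\otimes\omega=\eta_\infty$.
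\end{itemize}
If $V_u$ is hyperbolic, {\rm(2)} may be omitted.
\end{pro}

By (W2) and Theorem \ref{A}, the weak containment holds if and only if some limit of elements of $Y_0$ is compatible with $(u,\chi)$. We compare this with (1)--(3) in the next two paragraphs.

\subsection{Necessity.}
Let $y_n\to y=(H,\eta)$, with $y$ compatible. Let $\lambda_n$ represent $\eta_n$, with $\lambda_n\to\lambda$. As in \ref{choicef}, we obtain $\s_b$ and a form $f$ extending $u$, $\lambda$ and $\lim\lambda^s_{n|\s_b}$.

Put $S_2=H\cap T_u$. By Lemma \ref{rig} we may assume that $S_2\subset H_n$. Choose $S_2$-fixed forms $f_n^0\to f$ extending $\lambda_n$. Let $\s'$ be a complement of $\s_2=\h\cap\s_b$ in $\s_b$. We look for $z\in C^{S_2}$ and $\delta\in(\h_n^\perp)^{S_2}$ such that
$$f_n=e^z.(f_n^0+\delta)\quad\text{equals $u$ on $C^{S_2}$ and $\lambda_n^s$ on $\s'$.}$$
These equations depend analytically on $(\h_n,f_n^0,\lambda^s_{n|\s'})$, and for the limiting data they have the solution $(0,0)$.

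Their differential at this solution is surjective. Indeed, the values of $\delta$ on $\s'$ are arbitrary because $\s'\cap\h=0$. The variable $z$ has no first order effect on $\s'\subset\ft_u$, and $u([\cdot,\cdot])$ is non-degenerate on $C^{S_2}$. By the implicit function theorem there are solutions $(z_n,\delta_n)\to0$.

Replace $y_n$ by $e^{z_n}\cdot y_n$. It is represented by $f_n$, and $\lambda_n^s$ is unchanged. Since $f_n$ is fixed by $S_2$, it equals $u$ on all of $C$, and it equals $\lambda_n^s$ on $\s_2$. This proves (1) and (2).

By \ref{gen} we may assume that $S$ is constant. Then $S\subset H\cap G(u)$, $\eta_\infty=\eta_{|S}$, and $(\h_n)_S\simeq\h_S$. So $\omega$ and $\omega_{y|S}$ agree up to multiplicity, and (3) follows from (c).

\subsection{Sufficiency.}
We may assume that $f_n\to f$ and $y_n\to y=(H,\eta)$, with $\eta$ represented by $f$. Then (a) holds. For $X\in\ft_H\cap\ft_u$ we have $f_n(X^{H_n})\to f(X^H)$, so (2) gives (b).

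Let $R$ be as in Lemma \ref{lflat}. It is conjugate into $T_u$ by an element of $U(u)$. By (\ref{dec}), this element can be taken in $\exp(\uu(u)_R)\subset H$. So we may assume that $R\subset T_u$. We show that $R\subset S$. Then $\omega$ and $\omega_y$ agree on $R$ up to multiplicity, and (c) follows from (3).

Let $D$ be a stable complement of $\h_R$ in $\uu_R$. By Lemma \ref{rig}, $H_n=g_nH_n^0g_n^{-1}$ with $R\subset H_n^0$ and $g_n\to1$. By the inverse function theorem, $g_n\in e^{z_n}c_nH_n^0$, with $z_n\in D$ and $c_n\in G^R$, $z_n\to0$ and $c_n\to1$. Absorbing $c_n$ in $H_n^0$, we may assume that $g_n=e^{z_n}$.

Let $\varepsilon_n$ be the component of $f_n$ in $(\g^*)_R$. It tends to $0$, and it vanishes on $C$ by (1). We must show that $(z_n,\varepsilon_n)=0$ for large $n$. Otherwise, along a subsequence, there are scalars $r_n\to0$ such that $(z_n,\varepsilon_n)/r_n\to(z,\varepsilon)\ne0$.

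The form $f_n\circ\Ad(e^{z_n})$ vanishes on $(\h_n^0)_R$. Dividing by $r_n$ and passing to the limit, we get
$$\varepsilon(X)+u([z,X])=0\qquad(X\in\h_R).$$
Since $\uu(u)_R\subset\h_R$, the form $\varepsilon$ vanishes on $\uu(u)_R$. It also vanishes on $C$, so $\varepsilon=0$. Hence $z\ne0$ and $u([z,\uh])=0$.

For $X\in{\rm Lie}\,R$ we may take $X^{H_n}=\Ad(e^{z_n})X$. Then (2) gives
$$\varepsilon_n([z_n,X])+\tfrac12f_n([z_n,[z_n,X]])=O(|r_n|^3).$$
The first term is $o(|r_n|^2)$, so $u([z,[z,X]])=0$. By Lemma \ref{lflat}, $z\in\h_R$, which contradicts $0\ne z\in D$.

If $V_u$ is hyperbolic, neither (b) nor this last computation is needed. Proposition \ref{slice} is proved. \qed

\section{Proof of Theorem \ref{B}.}

\subsection{}
As there are finitely many types, we may assume that all elements of $\Omega$ have the same type $(S_0,V)$. Let $W$ be the anisotropic part of $V$. Let $K$ be the group of points of the Zariski closure of the image of $S_0$ in $Sp(W)$; it is compact. Write $t\mapsto\bar t$ for the map $S_0\to K$. Put
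$$J=K\ltimes\Heis(W),\qquad G^+=G\times J,$$
and let $Z$ be the centre of $\Heis(W)$. The group $G^+$ is again of the kind we consider, with $T^+=T\times K$.

Fix an irreducible representation $\rho$ of $J$ with $\rho_{|Z}=\psi$. We take for $\chi^0\in\W(V)=\W(W)$ the representation $t\mapsto\rho(\bar t)$.

Let $\pi'=\pi(l,\tau\chi^0)\in\Omega$. By \ref{pres}, $\pi'=\Ind_P^G(\tau\otimes\rho\circ\phi)$, where $\phi$ is now viewed as a homomorphism $P\to J$ and $\tau$ as a character of $P$. Define a pair $y(\pi')=(H,\eta)$ of $G^+$ by
$$H=\{(x,\phi(x)z),\ x\in P,\ z\in Z\},\qquad\eta(x,\phi(x)z)=\tau(x)\psi(z)^{-1}.$$
Inducing first to $P\times J$, and using the Plancherel theorem for $J$ with central character $\psi^{-1}$, we get
$$I(y(\pi'))\simeq\bigoplus_{\kappa\in\widehat K}\Ind_P^G\big(\tau\otimes(\kappa\rho)\circ\phi\big)\boxtimes\overline{\kappa\rho}.$$
The $\overline{\kappa\rho}$ form a discrete closed subset of $\widehat J$, and the term $\kappa=1$ is $\pi'\boxtimes\bar\rho$. Let $Y_0$ be the set of all conjugates of the pairs $y(\pi')$, $\pi'\in\Omega$. It follows that
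\begin{equation}\label{double}
\pi(u,\chi)\in\overline\Omega\iff\pi(u,\chi)\boxtimes\bar\rho\prec\bigoplus_{Y_0}I(y).
\end{equation}

The representation $\pi(u,\chi)\boxtimes\bar\rho$ has parameter $(u^+,\chi\otimes\bar\rho_{|K})$. Here $u^+=(u,e)$, where $e$ is the form on the Heisenberg algebra which vanishes on $W$ and is minus the identity on the centre. We have $T_{u^+}=T_u\times K$ and $V_{u^+}=V_u\oplus\overline W$. We apply Proposition \ref{slice} with the complement $C\oplus W$.

\subsection{}
Let $(H,\eta)\in Y_0$ be conjugate to $y(\pi')$, and let $f$ represent $\eta$. Suppose that $f$ vanishes on $W$, as required by (1). Then its restriction to $\uu^+$ is $(l',e)$ for some $l'\in\uu^*$. We claim:
\begin{itemize}
\item $\pi'=\pi(l',\tau\chi^0)$;
\item if $t\mapsto t^{l'}$ is the lift of $S_0$ to a reductive factor of $G(l')$, then the $(t^{l'},\bar t)$ form a reductive factor of $H$, on which $\eta$ equals $\tau$;
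\item $\uh$ is a maximal isotropic subspace for $(l',e)$.
\end{itemize}

Since the image of $\phi$ contains $W$, every conjugate of $y(\pi')$ is a conjugate under $G\times K$. The claims are invariant under $G\times K$, so we may assume that $(H,\eta)=y(\pi')$. Then $l'=l$ on $\fb$. By (\ref{puk}), $l'=x.l$ with $x\in\exp\fb_0$. As $(x,1)\in H$, we may assume that $l'=l$.

The first two claims are now clear. For the third, $\uh$ contains the radical of the form. Its image in $V_l\oplus\overline W$ is the sum of $L$ and of the diagonal in $(L^\perp/L)\oplus\overline W$, which is Lagrangian.

Conversely, let $(l',\tau\chi^0)$ be any parameter of $\pi'$, and let $\lambda$ represent $\tau$. Any $f$ which extends $(l',e)$ and satisfies $f(X^{l'},\bar X)=\lambda(X)$ on $\s_0$ represents a $G$-conjugate of $y(\pi')$.

\subsection{}
We can now translate Proposition \ref{slice}. The sequences $(y_n,f_n)$ correspond to sequences $(l_n,\chi_n)$ of parameters of elements of $\Omega$, where $f_n$ extends $(l_n,e)$. For $X\in\s_0$ and $X^+=(X,\bar X)$,
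$$f_n\big((X^+)^{H_n}\big)=\lambda_n(X),\qquad f_n(X^+)=\lambda_n(X)-\mu(l_n)(X).$$
The values of $f_n$ on a complement of $\{X^+\}$ in $\ft^+$ are free. So (1) can be achieved exactly when (i) holds, and (2) is equivalent to (ii).

The group $T_{u^+}\cap H_n\cap G^+(f_n)$ is the graph of $t\mapsto\bar t$ over $S=T_u\cap G(l_n)$. For this group, the third claim above gives $T^*(\uu^+/\uh_n)\simeq V\oplus\overline W$, and under this isomorphism $\eta_n=\chi_n\otimes\bar\rho$. Cancelling $\overline W$ and $\bar\rho$ turns (3) into (iii). With (\ref{double}), this proves the main assertion.

Finally, suppose that the weights of $T$ in $\uu$ are defined over $k$. Then all the modules $V_l$ and $N$ are hyperbolic, and $W=0$. So (2), and hence (ii), may be omitted. If $N=T^*L$, then $\omega=\chi_\infty\chi^{-1}\otimes L^2(L)$. The representation $L^2(L)$ is a multiple of the regular representation of $S$ modulo the kernel of its action. This gives the last assertion. \qed

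\section{Example.}\label{ex}

Let $G=T\ltimes\Heis(V)$, where $T$ is a compact torus of dimension one such that the quadratic form $v\mapsto B(v,Xv)$ is anisotropic for $0\ne X\in\ft$. Let $E^*$ be the central coordinate. Take $\epsilon_n\to0$ in a fixed square class of $k^\times$, so that the modules $V_{\epsilon_nE^*}$ are isomorphic. Fix a Weil representation $\chi_\infty$ of this module, and let $\Omega=\{\pi(\epsilon_nE^*,\chi_\infty)\}$.

We look for the characters $\chi$ of $T$ lying in $\overline\Omega$. Here $u=0$ and $\Sigma=\uu^*$. The moment of $\epsilon E^*+v$ is $\epsilon^{-1}$ times an anisotropic quadratic form in $v$. Since $\lambda_n$ is constant, (ii) forces $v=0$. Then $S=T$ and $N=V_{\epsilon_nE^*}$. By (iii), $\chi\in\overline\Omega$ if and only if $\chi$ occurs in $\chi_\infty$.

Take $k=\mathbb R$, and let $T=U(1)$ act on $V=\mathbb C^2$ with weights $2$ and $3$. For a suitable sign of $\epsilon_n$, we may take for $\chi_\infty$ the representation on the Fock space with weights $2i+3j$, $i,j\ge0$. The characters in $\overline\Omega$ are the $t^m$ with $m\in\{0,2,3,4,\dots\}$. On the other hand, the limit points of the coadjoint orbits in $\ft^*$ fill a half-line, which cannot detect the gap at $m=1$. This also shows that (ii) cannot be dropped in general. Indeed, the points $\epsilon_n(E^*+v)$, with $v$ generic, satisfy (i) and have $S=1$, so they would allow every $m$.

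If $k$ is $p$-adic and $T$ is the group of elements of norm one in a quadratic extension $V$ of $k$, the characters occurring in $\chi_\infty$ are selected by the signs of local $\varepsilon$-factors \cite{HKS}. These signs are therefore part of the topology of the dual of this four-dimensional solvable group.

\end{document}
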